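\documentclass[epj]{webofc}
\usepackage[varg]{txfonts}
\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ev}{E_{\rm vac}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}

\begin{document}
\title{A non-perturbative constraint on the running of $\alpha_s$ from the static energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\abstract{We prove that the energy between two static sources in Hamiltonian $SU(N)$ lattice gauge theory is given at weak coupling by its one-loop expression. The error bound is two-sided, includes all non-perturbative effects, and is uniform in the volume. It follows that the coupling defined by the static force runs with $\beta_0=11N/3$, over a range of distances that grows without bound in lattice units.}
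\maketitle

Measurements of the strong coupling at different scales are compared through the renormalization group equation
\begin{equation}
\mu\frac{d\alpha_s}{d\mu}=-\frac{\beta_0}{2\pi}\alpha_s^2+\dots,\qquad \beta_0=\frac{11}{3}N-\frac23 n_f .\label{rg}
\end{equation}
At low energies the input comes from $\tau$ decays~\cite{tau}, from quarkonium decays~\cite{ups}, and from lattice quantities such as the energy $E_0(r)$ of a static quark-antiquark pair. These determinations are reviewed in Ref.~\cite{review}. The series for $E_0(r)$ is known to three loops, with ultrasoft logarithms resummed~\cite{three}. It has been fitted to increasingly fine lattice data~\cite{fits}, most recently with the help of one-loop lattice perturbation theory~\cite{tum}.

All such fits assume that the exact lattice energy enters a perturbative regime, a point that Ref.~\cite{review} singles out as hard to establish. Even for a very small bare coupling $g$ it is not automatic. The static energy is a difference of two ground-state energies, so it involves infinite Euclidean time. In a large volume the theory has strongly coupled infrared modes at every $g$. Moreover, the singlet and octet states of the pair are split only at order $g^2$, which makes the fixed-order series infrared divergent at three loops~\cite{adm}. The exact results known to us are linear and perimeter bounds, concavity~\cite{exact}, and the upper bound given by the Coulomb-gauge potential~\cite{zw}. Rigorous weak-coupling work has dealt with effective actions, the free energy and vacuum estimates~\cite{rig}. To our knowledge, none of it gives a lower bound on $E_0(r)$ that matches even the tree-level term. Here we prove matching upper and lower bounds through one loop, the first order at which the coupling runs.

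We work in lattice units and without light quarks, on a three-dimensional periodic lattice whose side $M$ is a power of two. The links carry $U_l\in SU(N)$, $N\ge2$, and the generators obey $\tr t^at^b=\delta^{ab}/2$. With $\nabla_l^af=\partial_\epsilon f(e^{ig\epsilon t^a}U_l)|_{\epsilon=0}$, the Kogut--Susskind Hamiltonian~\cite{ks} is
\begin{equation}
H=-\frac12\sum_{l,a}(\nabla_l^a)^2+\frac12\sum_pW_p,\qquad W_p=\frac4{g^2}\re\tr(1-U_p).
\end{equation}
Its lowest eigenvalue $\Ev$, on the space of all functions of the links, belongs to a positive gauge-invariant function $\psi_0$. A pair at $x_1=0$, $x_2=r$ is described by $N\times N$ matrix functions with $\Psi(U^h)=h_{x_1}\Psi(U)h_{x_2}^{-1}$. The lowest eigenvalue on these functions is $\Ev+E_0(r)$.

Let $\int_k=\int_{[-\pi,\pi]^3}d^3k/(2\pi)^3$, $\hat k_i=2\sin(k_i/2)$, $\omega_k=|\hat k|$ and $C_F=(N^2-1)/(2N)$. Define the matrices $P_L(k)_{ij}=\hat k_i\hat k_j/\omega_k^2$, $P_T=1-P_L$ and $c_q={\rm diag}\,\cos(q_i/2)$. With $k'=k+q$, set
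\begin{align}
\Pi(q)=\frac1{12}\int_k\frac1{\omega_k}+\frac1{\omega_q^2}\int_k\bigg\{&\frac{3}{2\omega_k}\tr\big[P_L(k')c_qP_T(k)c_q\big]\nonumber\\
&-\frac{(\omega_{k'}-\omega_k)^2}{4\omega_k\omega_{k'}(\omega_k+\omega_{k'})}\tr\big[P_T(k')c_qP_T(k)c_q\big]\bigg\}.\label{Pi}
\end{align}

\medskip\noindent\textbf{Theorem.} \emph{There are positive constants $c,C,g_*$, depending only on $N$, such that for $g<g_*$, all $M\ge g^{-2}$ and $1\le|r|\le g^{-c}$,}
\begin{equation}
\left|E_0(r)-g^2C_F\int_q\frac{1-\cos q\cdot r}{\omega_q^2}\Big[1+g^2N\,\Pi(q)\Big]\right|\le Cg^{4+3c}.\label{main}
\end{equation}
\emph{Let $G$ be the Green function of $-\Delta$ on $\mathbb Z^3$ and $\alpha_0=g^2/(4\pi)$. For separations $r$ and $r+1$ in this range along an axis, the exact force coupling satisfies}
\begin{equation}
\alpha(r):=\frac{E_0(r+1)-E_0(r)}{4\pi C_F[G(r)-G(r+1)]}
=\alpha_0+\alpha_0^2\left[\frac{11N}{6\pi}\ln r+k_N+O(1/r)\right],\label{run}
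\end{equation}
\emph{where $k_N$ is a constant and the remainder is uniform in $g$ and $M$.}\medskip

Equation~(\ref{run}) is the running~(\ref{rg}) with $\mu=1/r$ and $n_f=0$. The two terms in braces in Eq.~(\ref{Pi}) are the lattice versions of the antiscreening and screening terms of formal Coulomb-gauge perturbation theory~\cite{coul}. The new statement is the bound on the remainder.

The proof has eight steps. Steps (i)--(iv) show that the gauge field is small in a cube of side $\sim g^{-7/10}$, with or without the sources. This size matters because the field energy of the pair beyond a distance $L$ is of order $g^2/L^3$, which is below $g^4$ only for $L\gg g^{-2/3}$. Step (v) identifies the fluctuations near the sources. Steps (vi) and (vii) give the two bounds in Eq.~(\ref{main}), and step (viii) gives Eq.~(\ref{run}).

We write $d$ for the lattice exterior derivative, $P_L=dGd^\dagger$, $\omega=\sqrt{-\Delta}$, $\langle z\rangle=1+|z|$ and $(A\times v)^c=f^{abc}A^av^b$. Two standard linear estimates are used throughout. First, $j$-th differences of the kernel of $(\mu^2-\Delta)^{-1}$, $0\le\mu\le1$, are $O(\langle z\rangle^{-1-j}e^{-c'\mu|z|})$. The versions for a torus or a cube follow by the method of images. Second, the resolvent at $i\mu$ of a bounded, finite-range, self-adjoint matrix decays exponentially, at a rate proportional to $\min(\mu,1)$~\cite{ct}.

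Below, $\Psi$ is either $\psi_0$ or a ground state of the pair, normalized with the matrix product $(f',f)=\tr f'^\dagger f/N$. The trial state $\psi_0$ times a Wilson line shows that its excitation energy $\varepsilon$ is $O(g^2|r|)$, so $\varepsilon\le g$. We denote by $\EE$ the expectation with density $|\Psi|^2$. We write $y\prec a$ if $(\EE|y|^p)^{1/p}\le C_{p,\delta}\,g^{-\delta}a$ for all $p,\delta>0$. This relation survives products, and maxima over $g^{-O(1)}$ sites. It implies $|y|\le g^{-\delta}a$ outside an event of negligible probability, where negligible means smaller than every power of $g$.

\medskip\noindent(i) We first bound the vacuum energy. With $E_{\rm free}=(N^2-1)\sum_k\omega_k$, we claim
\begin{equation}
\Ev\le E_{\rm free}+O(g^2M^3).\label{up}
\end{equation}
Let $A$ be Gaussian with covariance $(2\varpi)^{-1}$, where $\varpi=1$ on $\ker d$ and $\varpi=\omega$ on its complement. Put $\tilde U_l=\exp(igA_l/\sqrt{1+g^2|A_l|^2})$. This map is injective and its inverse Jacobian grows polynomially. Let $p$ be the density of $U=\tilde U^h$, with independent Haar-distributed $h_z$, and take $\sqrt p$ as the trial state. Odd moments of $A$ vanish, so the magnetic energy is $E_{\rm free}/2+O(g^2M^3)$.

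The electric energy is $\frac18\int|\nabla p|^2/p$. Let $v$ be the unit tangent vector of $\tilde U$ with link $l$ and color $a$, and let $\eta=Gd^\dagger v$ on the torus. In three dimensions $\|\eta\|_2=O(1)$. Subtract from $v$ the gauge variation $d\eta+O(g|A||\eta|)$. That variation is a translation of $h$ and integrates to zero. It does not act on the matrix ${\rm Ad}(h)$ relating $v$ to a tangent vector of $U$, because $\eta$ and $v$ have the same color. What remains is the vector field $\delta A=(1-P_L)v+gv_1(A)$. Here $v_1$ and its derivative have bounded mean square norm, and $v_1$ has mean $O(g)$, since its leading term is linear in $A$.

Gaussian integration by parts replaces this derivative by the factor $2\,\delta A\cdot\varpi A-{\rm div}\,\delta A$, whose mean square is $2v\cdot\varpi(1-P_L)v+O(g^2)$. By Jensen's inequality, $\int|\nabla p|^2/p$ is at most the sum of these mean squares over $l$ and $a$. The electric energy is thus at most $E_{\rm free}/2+O(g^2M^3)$, which proves Eq.~(\ref{up}).

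\medskip\noindent(ii) Next we write $H$ as a sum of squares plus a small error. Orient each link from its even to its odd coordinate. Base each plaquette at the corner with two even in-plane coordinates, and start along the lower axis. The following objects are then covariant under reflections in lattice planes, as well as under gauge transformations.

Let $B_p^a=(2/g)\im\tr t^aU_p$, so that $|B_p|^2\le W_p$. Let $\sD$ be the real symmetric matrix, acting on color vectors on links and plaquettes, whose only entries are $\sD^{ab}_{pl}=\sD^{ba}_{lp}=\nabla^b_lB^a_p$. It is bounded and has finite range. A superscript $0$ will mean $U=1$; thus $\sD^0$ is $d$ on links and $d^\dagger$ on plaquettes. Let $\rho$ be the largest power of two below $g^{-2/5}$. For dyadic $1\le s\le\rho$ define
\[
\sR_\mu=(\sD-i\mu)^{-1},\quad \tau_s=(1+s^2\sD^2)^{-1}=s^{-1}\im\sR_{1/s},\quad X_s=\chi(s\sD)B,\quad \chi(x)=\frac{x\sqrt{2+x^2}}{1+x^2}.
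\]
The field $X_s$ lives on links. It is a covariant approximation to $-\nabla\ln\psi_0$, in the spirit of the vacuum ansatz of Ref.~\cite{go}. Since $1-\chi(s\sD)^2=\tau_s^2$, we have the inequality of quadratic forms
\begin{equation}
2H\ge\sum_l|\nabla_l+X_{s,l}|^2+\|\tau_sB\|^2+\frac12\Tr\sD\chi(s\sD)+\sum_{l,a}\big[(\nabla_l^a\chi(s\sD))B\big]_l^a .\label{sos}
\end{equation}
The last two terms are ${\rm div}X_s$. To estimate them we use $\chi(s\sD)=\int\nu_s(d\mu)\re\sR_\mu$. The measure $\nu_s$ has an atom of mass $1/s$ at $\mu=1/s$, and density $\frac2\pi[1-(s^2\mu^2-1)^{-2}]^{1/2}$ for $\mu>\sqrt2/s$. On links $(d^\dagger d+\mu^2)^{-1}=(1+dd^\dagger/\mu^2)(\mu^2-\Delta)^{-1}$, and similarly on plaquettes. Hence
\begin{equation}
|\sR_\mu^0(z,z')|\lesssim\mu^{-1}\langle z-z'\rangle^{-3}e^{-c'\min(\mu,1)|z-z'|}.\label{R0}
\end{equation}
For $\mu\ge1$ the link--plaquette block gains a further factor $1/\mu$.

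For each site $z$, go to the complete axial gauge centered at $z$ and put $m_z^2=g^{-2}\sum_l|U_l-1|^2\langle l-z\rangle^{-6}$. In this gauge $|U_l-1|$ is at most a sum of $O(|l-z|)$ terms $|U_p-1|$. The exceptions are $O(M^2)$ links at distance $\sim M$. The Cauchy--Schwarz inequality and $M\ge g^{-2}$ give
\[
\sum_zm_z^2\lesssim\mathcal W:=1+\sum_pW_p .
\]
With $\sD'=\sD-\sD^0$, Eq.~(\ref{R0}) shows that $\sD'\sR^0$ maps a unit vector near $z$ to a vector of norm $O(gm_z/\mu)$.

Now expand $\sR=\sR^0-\sR^0\sD'\sR^0+\sR^0\sD'\sR\sD'\sR^0$. The color trace of an entry of $\sD'$ is of second order in $U-1$, because $su(N)$ has no invariant vector. The color trace of a diagonal entry of $\sR-\sR^0$ near $z$ is therefore $O(g^2m_z^2\mu^{-3})$. Since $\sD\re\sR_\mu=1-\mu\im\sR_\mu$, the trace in Eq.~(\ref{sos}) differs from its value at $U=1$ by $O(g^2s\mathcal W)$. From $1-|\chi(x)|\le(1+x^2)^{-2}$ we get $\frac12\Tr\sD^0\chi(s\sD^0)\ge2E_{\rm free}-O(M^3s^{-4}\ln2s)$.

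In the last term of Eq.~(\ref{sos}) we use $\nabla\sR=-\sR(\nabla\sD)\sR$. The matrix $\nabla_l^a\sD$ is $O(g)$ and supported next to $l$. Take the row $(l,a)$ of $\sR\nabla_l^a\sD$ and sum over $a$. At $U=1$ this is an invariant color vector, so it vanishes. In general it is therefore $O(g^2m_z(\mu^{-2}+\mu^{-1}))$, with $z$ an endpoint of $l$. We also have $\|\sR_\mu B\|\le\|B\|/\mu$ and, for $\mu\ge1/s$, $\|\sR_\mu B\|^2\le s^2\|B\|\|\tau_sB\|$. By Young's inequality the last term is at most
\[
Cg^2\big(\mathcal W+s^2\mathcal W^{3/4}\|\tau_sB\|^{1/2}\big)\le\tfrac12\|\tau_sB\|^2+O\big(g^2+(gs)^{8/3}\big)\mathcal W
\]
in absolute value. For $s\le\rho$, both $g^2s$ and $(gs)^{8/3}$ are at most $s^{-4}$. Using $\mathcal W\le1+2H$ and Eq.~(\ref{up}), we obtain
\begin{equation}
\sum_l|\nabla_l+X_{s,l}|^2+\|\tau_sB\|^2\lesssim H-\Ev+M^3s^{-4}\ln2s.\label{glob}
\end{equation}

\medskip\noindent(iii) We remove the factor $M^3$ with a chessboard estimate~\cite{fils}, following the ground-state argument of Ref.~\cite{kls}. Let $\mathcal K$ be a real symmetric operator that involves only the links of a cube of dyadic side $\ell<M$, and differentiates no link in its boundary. Let $e(\mathcal K)$ be the bottom of the spectrum of $H-\Ev+\mathcal K$. Then
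\begin{equation}
e(\mathcal K)\ge(\ell/M)^3\,e(\text{sum of all reflected copies of }\mathcal K).\label{chess}
\end{equation}

To prove this, cut the torus in halves along a face of the cube and the opposite plane. For fixed links in the two planes, a real wave function $\psi$ is a Hilbert--Schmidt kernel between the halves. The energies of the halves are linear in $\psi\psi^T$ and $\psi^T\psi$. Use $(\psi\psi^T)^{1/2}$ as a trial state for $\mathcal K$ plus its mirror image $\mathcal K'$, and $(\psi^T\psi)^{1/2}$ as a trial state without either. The sum of their energies is twice that of $\psi$, except for the electric energy of the links in the planes. That part cannot increase. Indeed, the two kernels are the diagonal blocks of the absolute value of $\left(\begin{smallmatrix}0&\psi\\\psi^T&0\end{smallmatrix}\right)$, and on self-adjoint operators the absolute value is a Hilbert--Schmidt contraction~\cite{ay}. Thus $2e(\mathcal K)\ge e(\mathcal K+\mathcal K')$, and repeated doubling gives Eq.~(\ref{chess}).

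Take $\ell\sim s|\ln g|^3$, and let $Q$ be the concentric cube of half the side. Restricting $\sD$ to the larger cube changes $X_s$ and $\tau_sB$ on $Q$ negligibly, uniformly in $U$. We may therefore apply Eq.~(\ref{chess}) to a small negative multiple of the part of Eq.~(\ref{glob}) that lies in $Q$. For any position of $Q$,
\begin{equation}
\sum_{l\in Q}|\nabla_l+X_{s,l}|^2+\|\tau_sB\|_Q^2\lesssim H-\Ev+s^{-1}|\ln g|^{10}.\label{loc}
\end{equation}
In the same way, $\sum_pW_p\le2H$ and $\Ev=O(M^3)$ give $W_p\lesssim H-\Ev+1$.

These inequalities control all moments, by an argument of Agmon type~\cite{ag}. Suppose that $y\ge0$ is Lipschitz and $y^2\lesssim H-\Ev+\lambda$. Evaluating this on $y^j\Psi$ gives
$\EE y^{2j+2}\lesssim(\lambda+\varepsilon)\EE y^{2j}+j^2\EE y^{2j-2}|\nabla y|^2$. By H\"older's inequality, with norms in $L^{2j+2}$,
\begin{equation}
\|y\|^2\le C_j\big(\lambda+\varepsilon+\|\nabla y\|\big).\label{mom}
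\end{equation}
The function $y=W_p^{1/2}$ has bounded gradient, so $W_p\prec1$.

\medskip\noindent(iv) We now construct a gauge in which the field is small. Define the link field
\[
Y_s=\sD^{-1}(1-\tau_s^2)B=(1+\tau_s)\re\sR_{1/s}\,B .
\]
Suppose that $U=e^{igA}$ with $|A|\le a$ on a ball of radius $sg^{-1/100}$, where $a\ge1$ and $gas\le g^{1/10}$. Near the center we may set $U=1$ outside the ball, with negligible error. Then $\sD=\sD^0+O(ga)$ and $B=\sD A+O(ga^2)$. By Eq.~(\ref{R0}), the Neumann series for $\sR_\mu$ converges on $\ell^\infty$ when $\mu\ge1/s$. Up to powers of $\ln g$, it gives $\sR_\mu=O(1/\mu)$ and $\sR_\mu-\sR_\mu^0=O(ga/\mu^2)$ on $\ell^\infty$. Using $\sD\tau_s=s^{-2}\re\sR_{1/s}$ and $\sD\re\sR_\mu=1-\mu\im\sR_\mu$, we find, again up to logarithms,
\begin{gather}
\tau_s^jB=(\tau^0_s)^jdA+O(ga^2)\quad(j=1,2),\qquad X_s=\chi(s\sD^0)\,dA+O(ga^2),\nonumber\\
Y_s=\big[1-(\tau_s^0)^2\big]A+O(gsa^2).\label{lin}
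\end{gather}

Since $W_p\prec1$, the axial gauge meets the hypothesis with $a\prec sg^{-1/100}$. So the absolute row sums of $\sR_\mu$ are $\prec1/\mu$, and $\sR_{1/s}B\prec s$ pointwise. The derivative of $\tau_sB$ along a unit vector $v$ is $\tau_s\sD v-s^{-1}\im\sR(\nabla_v\sD)\sR B$. Its norm on $Q$ is $\prec s^{-1}+gs\lesssim s^{-1}$. Equations~(\ref{loc}) and (\ref{mom}) then give
\begin{equation}
\|\tau_sB\|_Q^2\prec s^{-1}.\label{L2}
\end{equation}

Assume for the moment that the hypothesis holds around every site with $a\prec g^{-1/10}$, so that $ga^2\prec s^{-2}$. On exact plaquette fields, $\tau_s^0$ acts as $\kappa_s=(1-s^2\Delta)^{-1}$. This is a probability kernel with $\ell^2$ norm $O(s^{-3/2})$. Equations~(\ref{lin}) and (\ref{L2}) give
\begin{equation}
\tau_s^2B=\kappa_s\tau_sB+O(ga^2)\prec s^{-2},\qquad
Y_s-Y_{s/2}=3(5-3\tau_{s/2})\re\sR_{2/s}\,\tau_s^2B\prec s^{-1}.\label{pt}
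\end{equation}
Summing over scales gives $Y_s\prec1$. Now put $U'_l=e^{-igY_{s,l}}U_l$. By Taylor's formula, $B(U')=B-\sD Y_s+O(g|Y_s|^2)\prec s^{-2}$. As $U_p'$ is close to $1$, this means $|U_p'-1|\prec gs^{-2}$. In the axial gauge for $U'$ centered at $z$, we thus have $U=e^{ig\tilde A}$ with
\begin{equation}
\tilde A_l-Y_{s,l}\prec\langle l-z\rangle s^{-2}\qquad\text{for }|l-z|\le s^2g^{-1/10}.\label{gauge}
\end{equation}

The assumption on $a$ is removed in three rounds. The axial gauge for $U$ supplies it for $s\le g^{-0.09}$. Equation~(\ref{gauge}) then supplies it for $s\lesssim g^{-0.27}$, and on a second use for all $s\le\rho$. So Eqs.~(\ref{pt}) and (\ref{gauge}) hold for all $s\le\rho$. Let $\Lambda=[-L,L]^3$ with $L=\lfloor g^{-7/10}\rfloor$. Taking $s=\rho$ and $z=0$, we get $\tilde A\prec1$ and $\tilde A-Y_\rho\prec g^{1/10}$ on $2\Lambda$.

\medskip\noindent(v) Fix a small $\delta>0$. From here to the end of step (vii), $O(\cdot)$ and $\lesssim$ absorb fixed powers of $g^{-\delta}$ and of $|r|$. Let $\theta(U)$ be a smooth gauge-invariant cutoff with bounded gradient. We take it equal to $1$ when $\min_h\max_{l\in\Lambda}|U_l^h-1|\le g^{1-\delta}$, and to $0$ when this quantity exceeds $3g^{1-\delta}$. By step (iv), the event $\theta\neq1$ is negligible.

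On the support of $\theta$ we impose the Coulomb gauge in $\Lambda$, with free boundary conditions. The corresponding projectors $P^\Lambda_{L,T}$ have kernels $O(\langle l-l'\rangle^{-3})$. They differ from $P_{L,T}$ by $O(L^{-3})$ when $l'\in\Lambda/2$. Start from a gauge with field $\tilde A=O(1)$. A transformation $e^{ig\eta}$ with $\eta_0=0$ changes the field to $\tilde A-d\eta+\mathcal N$. For $\|d\eta\|_\infty\le g^{-2\delta}$, both $\mathcal N$ and its Lipschitz constant in $d\eta$ are $O(gL)$ in the maximum norm. So $d\eta=P_L^\Lambda(\tilde A+\mathcal N)$ is solved by contraction. Any two gauges with small field are related by a transformation of this type. We obtain a unique smooth $\Omega_z(U)$ with $\Omega_0=1$ and
\[
U^\Omega=e^{igA},\qquad A=P_T^\Lambda\tilde A+O(gL)=O(1).
\]
Extended by zero outside $\Lambda$, the field obeys $d^\dagger A=0$ on all of $\mathbb Z^3$.

The long-wavelength part of $A$ is small. Take $\tilde A$ from step (iv). By Eq.~(\ref{lin}), $\tilde A-d^\dagger Z\prec g^{1/10}$, where $Z=(1+\tau^0_\rho)\re\sR^0_{1/\rho}\tilde A\prec\rho$. Cut $Z$ off across a layer of width $\rho$ inside the boundary of $\Lambda$. Then $d^\dagger Z$ is in the range of $P_T^\Lambda$, and has changed by $\prec1$ on $O(\rho L^2)$ links. The projection of this change is $\prec\rho/L$ on $\Lambda/2$. Hence $A-Y_\rho\prec g^{1/10}$ there. Equations~(\ref{lin}) and (\ref{pt}) now give $\kappa_s^2A\prec1/s$ on $\Lambda/2$, for $s\le g^{-1/10}$.

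The Poisson kernel $e^{-t\omega}$ is a probability kernel with mass $O(t/R)$ beyond distance $R$. For $t\ge1$ it obeys $\|e^{-t\omega}\|_{\ell^2}\lesssim t^{-3/2}$ and $\|\Delta e^{-t\omega}\|_{\ell^1}\lesssim t^{-2}$. Splitting $A=\kappa_s^2A+(1-\kappa_s^2)A$ with $s\sim t_1^{1/2}$, we get
\begin{equation}
e^{-t_1\omega}A\prec g^{1/40}\quad\text{on }\Lambda/4,\qquad t_1=g^{-1/20}.\label{low}
\end{equation}

We describe tangent vectors by $\Omega_z\,\delta U_l\,\Omega_{z'}^{-1}=e^{igA_l/2}\,igv_l\,e^{igA_l/2}$, for $l=(z,z')$. This defines orthonormal vector fields $e_i$, with $i=(l,a)$. A gauge variation is $v=-d_U\eta$, where
\[
d_U\eta={\rm Ad}(e^{igA/2})\eta_{z'}-{\rm Ad}(e^{-igA/2})\eta_z=d\eta-gA\times\bar\eta+O(g^2|d\eta|+g^3|\bar\eta|)
\]
and $\bar\eta_l=(\eta_z+\eta_{z'})/2$. Along a unit vector $v$ the frame changes by $\delta\Omega_z=ig(\eta_z-\eta_0)\Omega_z$, where we take $\eta$ with mean zero. Differentiating the gauge condition and using $\|\eta\|_2\lesssim L\|d\eta\|_2$ gives, in $\ell^2$,
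\begin{equation}
d\eta=P_L^\Lambda(v+gA\times\bar\eta)+O(g^2)=P_L^\Lambda v+O(gL).\label{eta}
\end{equation}
In three dimensions $\|\eta\|_\infty\lesssim\|d\eta\|_2$. Hence $\nabla\Omega_z$, ${\rm div}\,e_i$ and $[e_i,e_j]$ are $O(g)$, and $e_jA_i=(P^\Lambda_T)_{ij}+O(gL)$.

From now on $f=\Psi/\psi_0$, and integrals and norms over $U$ carry the weight $\psi_0^2$. Equation~(\ref{loc}) with $s=\rho$, together with $\|\nabla f\|^2=2\varepsilon$, gives $\EE|X_{\rho,l}+\nabla_l\ln\psi_0|^2\lesssim1/\rho$. The measure $\nu_\rho$ differs from $2d\mu/\pi$ by $O(1/\rho)$ in total variation. So Eq.~(\ref{lin}) gives $X_\rho=\omega A+O(1/\rho)$ on $\Lambda/2$. Integrating by parts, we find for smooth $y$ supported in the support of $\theta$
\begin{align}
\int\big[2(\omega A)_i\,y-e_iy\big]&=O(g^{1/5})\,\big\|y/|f|\big\|\qquad(i\in\Lambda/2),\label{ibp1}\\
\int\Big[A_i\,y-\frac12\sum_{j\in\Lambda/2}k_{ij}\,e_jy\Big]&=O(g^{1/40})\,\big\|y/|f|\big\|\qquad(i\in\Lambda/4).\label{ibp2}
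\end{align}
Here $k=\int_0^{t_1}e^{-t\omega}dt$, whose row sums are $t_1$. The second line follows from the first, Eq.~(\ref{low}), and $A=k\omega A+e^{-t_1\omega}A$. With $y=\theta^2|f|^2A_j$ it gives, in both states,
\begin{equation}
\EE\,\theta^2A_iA_j=\Gamma_{ij}+O(g^{1/40})\quad(i,j\in\Lambda/4),\qquad\Gamma=\frac{P_T}{2\omega}.\label{two}
\end{equation}

\medskip\noindent(vi) The static energy is the minimum of $\frac12\|\nabla f'\|^2/\|f'\|^2$ over covariant matrix functions $f'$. We express these in the Coulomb frame, so that the matrix $1$ stands for $\Omega_{x_2}$. Let $T_1^af=t^af$ and $T_2^af=-ft^a$. Gauss's law states that the derivative of $f$ along $d_U\eta$ is $-ig\sum_j\eta^a(x_j)T_j^af$.

Let $\zeta$ equal $1$ on $\Lambda/4$ and $0$ outside $\Lambda/2$, with $d\zeta=O(1/L)$. Define
\[
\gamma_j(z)=\zeta(z)G(z-x_j),\qquad J=d_U(\gamma_1T_1+\gamma_2T_2),\qquad\cD=\nabla+igJ .
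\]
Expanding the product and applying Gauss's law to the cross terms gives the pointwise identity
\begin{equation}
(\nabla f',\nabla f)=(\cD f',\cD f)+g^2(f',\cV f),\qquad\cV=2\sum_{j,m}\gamma_m(x_j)\,T_m\cdot T_j-J\cdot J.\label{id}
\end{equation}
We have $\cV=\sum_{j,m}G(x_j-x_m)T_j\cdot T_m+O(1/L)+O(g)$, where the $O(1/L)$ term does not depend on $A$ and does not mix singlet and octet. Put $\phi=G(\cdot-x_1)-G(\cdot-x_2)=O(\langle z\rangle^{-2})$. The leading term of $\cV$ equals $v_0=C_F\|d\phi\|^2$ on the singlet and $v_0+NG(r)$ on the octet.

On the singlet, $J$ contains only the combination $\zeta\phi$. The cutoff then costs $C_F\|d(\phi-\zeta\phi)\|^2=O(L^{-3})$. Let $n=g^{-1/1000}$. From $\tr{\rm Ad}(e^{igA})=N^2-1-g^2N|A|^2/2+O(g^4)$ we find
\begin{align}
(1,\cV1)&=v_0-\frac{g^2}2\sum_{|l|\le n}\phi_z\phi_{z'}|A_l|^2+O(g^2/n),\label{V11}\\
\cV1&=v_0\,1+g\sum_iA_iw_i+O(g^2).\label{V1}
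\end{align}
Here the $w_i$ are constant matrices of size $O(\langle l\rangle^{-4})$.

We next compute $\cD1$ on a unit vector $v$. Let $\phi_\Lambda=\phi+O(L^{-2})$ be the dipole potential in $\Lambda$ with free boundary conditions. By Eq.~(\ref{eta}), the $\nabla$ term is
\[
-ig(\eta_{x_1}-\eta_{x_2})=-ig\sum_l d\phi_\Lambda\,(v+gA\times\bar\eta)+O(g^3).
\]
The identities $d(\phi_\Lambda\eta)=\bar\phi_\Lambda d\eta+\bar\eta\,d\phi_\Lambda$ and $d^\dagger A=0$ give $\sum d\phi_\Lambda A\times\bar\eta=-\sum\bar\phi_\Lambda A\times d\eta$. The $J$ term is $ig\sum_l[d(\zeta\phi)v+g\overline{\zeta\phi}\,A\times v]+O(g^3)$. The terms of order $g$ cancel up to $O(gL^{-3/2})=O(g^{2.05})$. Let $\Phi$ be multiplication by $\bar\phi_l$, restricted to $|l|\le n$. Then
\begin{equation}
\cD1(v)=ig^2\sum_l\big[(1+P_L)\Phi A\big]_l\times v_l+O(g^2n^{-1/2}).
\end{equation}

The screening cloud is included through the kernels
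\[
S=\int_0^{n^2}e^{-t\omega}\,\Phi\,e^{-t\omega}dt,\qquad K=\omega S-S\omega .
\]
The first is symmetric and the second antisymmetric. Their entries have absolute sum $O(n^3)$. We restrict both to $|l|,|l'|\le n^6$, which removes entries of absolute sum $O(1/n)$. Our trial function is $\theta F$, with
\[
F=\exp\Big(-\frac{ig^2}2\sum_l(KA)_l\times A_l\Big)\in SU(N).
\]
Because $F\in SU(N)$, we have $(F,\cD F)=0$ exactly. Differentiating the exponent gives
\begin{equation}
\cD F(v)=ig^2\sum_lb_l\times v_l+O(g^2n^{-1/2}),\qquad b=(1+P_L)\Phi A-P_TKA.\label{DF}
\end{equation}
Before the restriction, $\omega S+S\omega=\Phi-e^{-n^2\omega}\Phi e^{-n^2\omega}$. So we also have, in $\ell^2$,
\begin{equation}
b=2S\omega A+P_L(\Phi+K)A+O(1/n).\label{b}
\end{equation}

Let $\mathcal E=|\cD F|^2+g^2(F,\cV F)$. The main term of Eq.~(\ref{DF}) has squared norm $g^4\|b\|^2/2$, and Eq.~(\ref{V11}) holds with $F$ in place of $1$. The quadratic forms in $A$ that appear have coefficients of absolute sum $O(n^6)$, so Eq.~(\ref{two}) evaluates their means.

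As $n\to\infty$, the map $A\mapsto b$ sends a transverse mode $k$ to $k'$ with the kernel $[2P_L(k')+2\omega_kP_T(k')/(\omega_k+\omega_{k'})]\,c_q\hat\phi(q)$. Passing to this limit costs $O(n^{-1/2})$, because $\int_k1/\omega_k$ converges and $\sum_{|z|>n}\phi_z^2=O(1/n)$. Write $t_{L,T}=\tr[P_{L,T}(k')c_qP_T(k)c_q]$. In both states we obtain
\begin{align}
\EE\,\theta^2\mathcal E=g^2v_0+g^4NC_F\bigg\{&\int_q|\hat\phi(q)|^2\int_k\left[\frac{2t_L}{\omega_k}+\frac{2\omega_kt_T}{(\omega_k+\omega_{k'})^2}\right]\nonumber\\
&-\sum_l\phi_z\phi_{z'}\Gamma_{ll}\bigg\}+O(g^4n^{-1/2}).\label{mean}
\end{align}
Now $\phi_z\phi_{z'}=\bar\phi^2-(d\phi)^2/4$ and $\Gamma_{ll}=\frac13\int_k1/\omega_k$. The $(d\phi)^2$ part gives the first term of $\Pi$. The $\bar\phi^2$ part subtracts $(t_L+t_T)/(2\omega_k)$ from the square bracket. Symmetrizing the coefficient of $t_T$ in $k$ and $k'$ gives the braces in Eq.~(\ref{Pi}). Finally, $|\hat\phi|^2=2(1-\cos q\cdot r)/\omega_q^4$. The right side of Eq.~(\ref{mean}) is thus $2E_1+O(g^4n^{-1/2})$, where $E_1$ is the one-loop expression in Eq.~(\ref{main}). Using it in the vacuum, the variational principle gives
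\begin{equation}
E_0(r)\le E_1+O(g^4n^{-1/2}).\label{upper}
\end{equation}

\medskip\noindent(vii) For the lower bound, let $\Psi$ be the ground state of the pair. Then $\int(\nabla f',\nabla f)=2E_0\int(f',f)$ for all $f'$. For the test functions below, which obey $|f'|\le|f|$, we may replace $f$ by $\theta f$ with negligible error. Decompose
\[
\theta f=uF+w,\qquad(F,w)=0,
\]
with $u$ a gauge-invariant scalar. Equations~(\ref{id}) and (\ref{V11}) and the octet gap give
\[
2E_0\ge\|\cD(\theta f)\|^2+g^2\Big[v_0+\tfrac12NG(r)\|w\|^2-O(g)\|w\|-O(g^2)\Big].
\]
Comparison with Eq.~(\ref{upper}) yields $\|w\|\lesssim g$ and $\|\cD(\theta f)\|\lesssim g^2$. Step (vi) also showed that $\EE\,\theta^2|\cD F|^2\lesssim g^4$. Differentiating $u=(F,\theta f)$, we conclude that
\begin{equation}
\|w\|\lesssim g,\qquad\|\nabla u\|+\|\cD w\|\lesssim g^2.\label{apr}
\end{equation}

Now take $f'=uF$. Since $(F,\cD F)=0$ and $(F,\cD w)=-(\cD F,w)$, we get, up to a negligible error,
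\begin{align}
2E_0\|u\|^2={}&\|\nabla u\|^2+\int|u|^2\mathcal E-\int\nabla u^*\cdot(\cD F,w)\nonumber\\
&+g^2\int u^*(\cV F,w)+\int u^*(\cD F,\cD w).\label{split}
\end{align}
The third term is $O(g^5n^3)$. Equation~(\ref{apr}) alone bounds the last two terms only by $O(g^4)$, and we must do better.

In the fourth term we insert Eq.~(\ref{V1}), which leaves $g^3\sum_i\int A_iy_i+O(g^5n^3)$ with $y_i=u^*(w_i,w)$. The links with $|l|>n$ contribute $O(g^4/n)$. For the others we apply Eq.~(\ref{ibp2}). In the Coulomb frame $\cD$ is $O(g)$ on constant matrices. So Eq.~(\ref{apr}) gives $\int|e_jy_i|\lesssim g^2|w_i|$ and $\|y_i/|f|\|\lesssim g|w_i|$. These links contribute $O(g^5t_1+g^{4+1/40})$.

In the fifth term we insert Eqs.~(\ref{DF}) and (\ref{b}). The remainders cost $O(g^4n^{-1/2})$. The longitudinal part of $b$ is a gradient, and its potential can be cut off at distance $n^7$ with an $\ell^2$ error $O(1/n)$. Its contribution is $g^2$ times values of $\cD w$ on vectors $d\eta$, with $\eta$ supported in that ball. For such $\eta$, $\sum_ld\eta\,d\gamma_j=\eta(x_j)$. By Gauss's law, the terms of order $g$ in $\cD w(d_U\eta)$ then cancel, and
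\[
|\cD w(d\eta)|\lesssim n^{20}\big(g|\cD w|+g^2|w|\big).
\]
The longitudinal part thus contributes $O(g^5n^{20})$.

There remains
\[
\sum_{i,j}\int2(\omega A)_j\,u^*(\sigma_{ij},\cD_iw),\qquad\sigma_{(l,a)(l',b)}=ig^2S_{ll'}f^{bac}t^c .
\]
By Eq.~(\ref{ibp1}), we may replace $2(\omega A)_j$ by the derivative $e_j$, at a cost $O(g^{4+1/5}n^3)$. When $e_j$ acts on $u^*$ or on $\sigma$, the result is $O(g^5n^3)$. When it acts on $\cD_iw$, only the commutator survives, because $\sigma_{ij}=-\sigma_{ji}$. Since $J_i=O(1)$ and $e_jJ_i=O(g)$, we have $[\cD_j,\cD_i]=\cD_{[e_j,e_i]}+O(g^2)$. This part is therefore $O(g^2n^3)(g\|\cD w\|+g^2\|w\|)=O(g^5n^3)$.

In Eq.~(\ref{split}) we now drop $\|\nabla u\|^2\ge0$. We have $|u|^2=\theta^2|f|^2-|w|^2$ and $\mathcal E-g^2v_0=O(g^4n^6)$ pointwise. Equation~(\ref{mean}), used this time in the ground state of the pair, gives
\[
E_0(r)\ge E_1-O(g^4n^{-1/2}).
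\]
The errors here and in Eq.~(\ref{upper}) are $g^{4+1/2000}$ times fixed powers of $g^{-\delta}$ and $|r|$. Choosing $\delta$ and $c$ small enough proves Eq.~(\ref{main}).

\medskip\noindent(viii) The function $\Pi$ is smooth for $q\ne0$, as one sees by separating the points $k=0$ and $k'=0$ with a partition of unity. For fixed $k\neq0$ the braces in Eq.~(\ref{Pi}) are $O(q^2)$, since $t_L$ is the squared norm of a vector that vanishes at $q=0$. For $|q|\ll|k|\ll1$, with $\vartheta$ the angle between $q$ and $k$, they reduce to
\[
\frac{q^2}{|k|^3}\left(\frac32\sin^2\vartheta-\frac14\cos^2\vartheta\right).
\]
The angular average of the last factor is $1-\frac1{12}=\frac{11}{12}$.

Split the $k$ integral into smooth dyadic shells, and expand in $q$ on those with $|k|\gg|q|$. Cubic symmetry makes the quadratic term proportional to $q^2$. On the remaining shells, the integrand equals its rotation-invariant continuum form up to relative corrections $O(q^2)$. Summing the shells gives
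\[
\Pi(q)=\frac{11}{24\pi^2}\ln\frac1{|q|}+{\rm const}+\Pi_1(q),\qquad\partial^j\Pi_1=O(|q|^{1-j}).
\]
The Fourier transform of $q^{-2}\ln(1/|q|)$ is $(\ln r+\gamma_E)/(4\pi r)$. The remainders contribute $O(r^{-2})$ to the transform and $O(r^{-3})$ to its first difference. Since $G(r)-G(r+1)=[1+O(1/r)]/(4\pi r^2)$ and $g^{3c}r^2\le1/r$, Eq.~(\ref{main}) implies Eq.~(\ref{run}). This completes the proof.

\medskip
We close with the limits of the result. It concerns the pure gauge theory in its Hamiltonian form, and it stops at one loop. We have not optimized $c$ or evaluated $C$ and $g_*$. The theorem therefore does not certify present simulations or change the value of $\alpha_s(M_Z)$. The distances it covers diverge in lattice units as $g\to0$, but remain far below the confinement scale. Within that range, the perturbative behaviour of the static energy and the one-loop running of its coupling hold with no assumption about the infrared dynamics.

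\end{document}
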